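\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{ass}[theo]{Assumption}
\newtheorem{exmp}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\kk}{\overline{k}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\nd}{\mathrm{nd}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
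\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}

\title[Uniform bounds for zero-cycles]{Uniform bounds for zero-cycles on abelian varieties and geometrically Kummer $K3$ surfaces over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be an extension of $\Q_p$ of degree $n$, and let $X/k$ be an abelian surface or a $K3$ surface that is geometrically a Kummer surface. We show that the Albanese kernel of $X$ is the direct sum of a divisible group and a finite group of order at most $p^{cn}$, where $c$ is an absolute constant. Nothing is assumed about $p$, the reduction type or the isogeny class, and the bound is best possible up to the value of $c$. This is a uniform version, for these surfaces, of a conjecture of Colliot-Th\'el\`ene and of Raskind and Spiess. For abelian varieties of any dimension we obtain a similar bound after multiplying by an integer that depends only on the dimension. The main step is a bound for the Somekawa $K$-groups of arbitrary abelian varieties with split semistable reduction.
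\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a smooth projective geometrically connected variety over a field $k$. The Chow group $\CH_0(Y)$ contains the subgroup $A_0(Y)$ of classes of degree zero, which contains the kernel $T(Y)$ of the Albanese map $A_0(Y)\to\Alb_Y(k)$. For a $K3$ surface these two subgroups agree. We write $T(Y)_{\nd}$ for the quotient of $T(Y)$ by its maximal divisible subgroup. It is isomorphic to a direct summand of $T(Y)$. This article is about the size of $T(Y)_{\nd}$ when $k$ is a $p$-adic field and $Y$ varies.

\subsection{Results for surfaces}
Our starting point is the following conjecture.

\begin{conj}[\cite{CT95}, {\cite[Conjecture 3.5.4]{RS}}]\label{conj}
If $k$ is a finite extension of $\Q_p$, then $T(Y)_{\nd}$ is finite.
\end{conj}

Saito and Sato \cite{SS} treated the part prime to $p$. At $p$, Raskind and Spiess \cite{RS} handled products of curves whose Jacobians have split semi-ordinary reduction, and Gazaki and Leal \cite{GLe} handled products of split semistable elliptic curves with at most one supersingular factor. The work closest to ours is \cite[Theorem 1.2]{GLo}. There Gazaki and Love consider \emph{geometrically Kummer} $K3$ surfaces $X$, meaning that $X_{\kk}\simeq\Kum(A)$ for an abelian surface $A$. They prove the conjecture for $A$ and $X$ when $A$ is isogenous to a product of elliptic curves that are not both potentially supersingular. When $A$ is geometrically simple with split semi-ordinary reduction, they show that $A_0(X)_{\nd}$ is torsion.

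For two supersingular elliptic curves, evidence was given in \cite{DLP}. Hiranouchi \cite{Hir} has shown that in this case the cycle class map modulo $p$ can fail to be injective, so that \'etale cohomology does not directly bound $T(Y)/p$.

We remove the hypotheses of \cite[Theorem 1.2]{GLo}, and we bound the finite group independently of the surface.

\begin{theo}\label{main}
(cf.~Section \ref{surfaces}) There is an absolute constant $c$ with the following property. Let $p$ be any prime, and let $k/\Q_p$ have degree $n$ and ramification index $e$. Let $X$ be an abelian surface or a geometrically Kummer $K3$ surface over $k$.
\begin{enumerate}
\item[(i)] The group $T(X)_{\nd}$ is finite, and $|T(X)_{\nd}|\le p^{cn}$.
\item[(ii)] If the abelian surface involved has potentially good reduction, then the exponent of $T(X)_{\nd}$ is at most $p^ce^2$.
\end{enumerate}
\end{theo}

The point of the theorem is its uniformity. These surfaces do not form a bounded family, and their reduction may be arbitrarily bad. Nevertheless, only finitely many groups $T(X)_{\nd}$ occur over a given $k$. The bound in (i) is optimal apart from the constant: for all $p$ and $n$ there are surfaces of both kinds with $|T(X)_{\nd}|\ge(p^n-1)/2$ (Example \ref{sharp}). The examples in \cite[Section 3.2]{GLo} show that the exponent in (ii) can exceed $e$.

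\subsection{Abelian varieties and Somekawa $K$-groups}
In higher dimensions we prove the following.

\begin{theo}\label{abelian}
(cf.~Section \ref{abvar}) For every $g$ there are positive integers $N(g)$ and $c(g)$ such that, for every $p$, every $k/\Q_p$ of degree $n$ and every abelian variety $A/k$ of dimension $g$, the group $N(g)\cdot T(A)_{\nd}$ is finite of order at most $p^{c(g)n}$.
\end{theo}

Both theorems are deduced from a result on Somekawa $K$-groups.

\begin{theo}\label{somekawa}
(cf.~Section \ref{proofsom}) Let $k/\Q_p$ have degree $n$ and ramification index $e$. Let $A_1,\dots,A_r$ be abelian varieties over $k$ of dimension at most $g$ with split semistable reduction, and put $K=K(k;A_1,\dots,A_r)$.
\begin{enumerate}
\item[(i)] If $r\ge3$, then $K$ is divisible.
\item[(ii)] If $r=2$, then $|K_{\nd}|\le p^{c(g)n}$, where $c(g)$ depends only on $g$.
\item[(iii)] If $r=2$ and both varieties have good reduction, then $K_{\nd}$ is a $p$-group of exponent at most $p^ce^2$, where $c$ is absolute.
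\end{enumerate}
\end{theo}

Two natural statements are not reached here. For $g\ge3$ we do not control the $N(g)$-torsion of $T(A)_{\nd}$, so Theorem \ref{abelian} falls short of Conjecture \ref{conj} for all abelian varieties. We also do not know whether Theorem \ref{main}(i) holds for all $K3$ surfaces.

The proof counts the characters of $K$. The projection formula, used as in \cite{RS,GLe}, reduces the problem to formal groups. We then exploit Weil reciprocity by restricting a character to curves. On unramified points this yields a leading term, modelled on Kato's refined Swan conductor \cite{Kato} and on the evaluation formulas of Bright and Newton \cite{BN}. On tamely ramified points it shows that the character is governed by a derivation of $\cO_k$, as the Hilbert symbol is in the classical explicit reciprocity laws (compare \cite{Kur}). This derivation solves a linear differential equation, whose solutions we count. We pass to zero-cycles with the Fourier transform \cite{Bea,DM} and the symbols $\{a,\dots,a\}$ of \cite{Gaz}. The final descent for surfaces is a quantitative form of the one in \cite{GLo}.

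\subsection{Notation}
Throughout, $k/\Q_p$ has degree $n$, ramification index $e$, ring of integers $\cO$, maximal ideal $\fm=(\pi)$ and residue field $\kappa$ of order $q$. Thus $q^e=p^n$. We write $W=W(\kappa)$, and $\fD$ is the different of $k/\Q_p$. The letters $F,L$ denote finite extensions of $k$, with $\cO_L,\fm_L,\kappa_L$ defined accordingly.

The valuation $v$ is normalized by $v(p)=1$. For a vector, matrix or power series, $v$ is the infimum over the entries or coefficients. A series is \emph{bounded} if this infimum is not $-\infty$. Angle brackets, as in $\cO_F\langle s\rangle$, denote series whose coefficients tend to $0$.

We fix an additive character $\psi:k\to\Q_p/\Z_p$ that is trivial on $\fm$ but not on $\cO$, and set $\psi_L=\psi\circ\Tr_{L/k}$. If $L/k$ is tamely ramified, then $\psi_L$ is trivial on $\fm_L$ but not on $\cO_L$.

A \emph{character} of an abelian group $M$ means a homomorphism $M\to\Q/\Z$ of finite order, and $M^*$ is the group of characters. If $M^*$ is finite of exponent $N$, then $NM$ is divisible, so $M_{\nd}=M/N$ is finite and dual to $M^*$. Note also that $M\mapsto M_{\nd}$ is an additive functor.

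\section{Somekawa $K$-groups and their characters}

In this section we reduce Theorem \ref{somekawa} to a question about formal groups, and we extract two consequences of Weil reciprocity.

\subsection{Background and notation}
Let $M_1,\dots,M_r$ be Mackey functors on the finite extensions of $k$. Their Mackey product $M_1\otimes\dots\otimes M_r$, evaluated at $k$, is generated by multilinear symbols $\{a_1,\dots,a_r\}_L$ with $a_i\in M_i(L)$. The relations are given by the projection formula
\[\{a_1,\dots,\Nm_{L'/L}a_i',\dots,a_r\}_L=\{a_1,\dots,a_i',\dots,a_r\}_{L'}.\]
For abelian varieties $A_i$, the group $K(k;A_1,\dots,A_r)$ of \cite{Som} is the quotient of their Mackey product by Weil reciprocity:
\[\sum_{y\in C}\ord_y(f)\{g_1(y),\dots,g_r(y)\}_{k(y)}=0\]
for every smooth projective curve $C/k$, all morphisms $g_i:C\to A_i$ and all $f\in k(C)^\times$.

\begin{ass}
Until the end of Section \ref{local}, we have $r\ge2$, and $A_i$ is an abelian variety of dimension $g_i\le g$ with split semistable reduction. This means that the identity component $\cA_i$ of its N\'eron model has as special fiber an extension of an abelian variety by a split torus. We put $K=K(k;A_1,\dots,A_r)$.
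\end{ass}

We use the Mackey functors
\[\ol A_i(L)=\cA_i(\kappa_L),\qquad \wh A_i(L)=\ker\big(\cA_i(\cO_L)\to\cA_i(\kappa_L)\big),\qquad \sZ(L)=L^\times/\cO_L^\times.\]
By Raynaud's uniformization \cite[Section 1]{BL}, the functor $L\mapsto A_i(L)/\cA_i(\cO_L)$ is a quotient of $\sZ^g$. The groups $\cA_i(\ol\kappa)$ and $\wh A_i(\kk)$ are divisible, and $\wh A_i(L)$ is divisible by every integer prime to $p$. For unramified extensions the norm is surjective on $\wh A_i$, on $\ol A_i$ by Lang's theorem, and hence on the integral points of $\cA_i$.

\subsection{Reduction to formal groups}
Let $\wh K\subset K$ be generated by the symbols with $a_i\in\wh A_i(L)$ for all $i$.

\begin{lem}\label{mackey}
\begin{enumerate}
\item[(i)] A Mackey product is divisible if two of its factors form one of the pairs $(\ol A_i,\ol A_j)$, $(\ol A_i,\wh A_j)$, $(\sZ,\sZ)$, $(\sZ,\wh A_j)$.
\item[(ii)] The group $\sZ\otimes\ol A_j$ is a quotient of $\cA_j(\kappa)$.
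\end{enumerate}
\end{lem}

\begin{proof}
We omit the other entries of a symbol, since they are only restricted to larger fields. For the first two pairs, the first entry becomes divisible by a given integer over an unramified extension, and the second entry is a norm from that extension.

Let $1_L\in\sZ(L)$ be the class of a uniformizer. The projection formula gives
\begin{align}
\{1_L,b\}_L&=\{1_{L'},b\}_{L'}&&\text{if $L'/L$ is totally ramified,}\label{ram}\\
\{1_L,\Nm b'\}_L&=\{1_{L'},b'\}_{L'}&&\text{if $L'/L$ is unramified.}\label{unr}
\end{align}
These imply (ii). They also settle $(\sZ,\sZ)$, because $1_L$ restricts to $[L':L]\,1_{L'}$ in \eqref{ram}.

It remains to show that $\{1_L,b\}_L$ is divisible by $p$ for $b\in\wh A(L)$, where $A=A_j$. By \eqref{ram} and \eqref{unr} we may assume that $\wh A[p]$ is $L$-rational and that $|\kappa_L|>2p^{2g+1}$. Let $c_b:\mathrm{Gal}(\kk/L)\to\wh A[p]$ be the Kummer homomorphism of $b$, and let $I$ be the inertia group. Call $b$ \emph{good} if $c_b(I)=\wh A[p]$. A good $b$ becomes divisible by $p$ in a totally ramified extension, so its symbol is divisible by $p$.

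Let $H\subset\wh A[p]$ be a hyperplane, put $A'=A_L/H$, and let $\varphi:\wh A'\to\wh A$ be induced by $[p]$. If $c_b$ takes values in $H$, then $b\in\varphi(\wh A'(L))$. The map $\varphi$ has a nontrivial kernel, so its tangent map is not surjective modulo $\fm_L$. Thus $\varphi(\wh A'(L))$ has index at least $|\kappa_L|$. There are only $p$ unramified homomorphisms to $\wh A[p]/H$, so the subgroup $\{b:c_b(I)\subset H\}$ has index at least $|\kappa_L|/p$. There are fewer than $p^{2g}$ hyperplanes. Hence the good elements have Haar measure greater than $1/2$, and every $b$ is a difference of two of them.
\end{proof}

\begin{prop}\label{nonformal}
The group $K/\wh K$ is divisible if $r\ge3$, or if all $A_i$ have good reduction. If $r=2$, then $|(K/\wh K)^*|\le q^{6g^2}$.
\end{prop}

\begin{proof}
Filter $A_i(L)$ by $\wh A_i(L)\subset\cA_i(\cO_L)$. This gives a finite filtration of $K/\wh K$ whose graded pieces are quotients of products $M_1\otimes\dots\otimes M_r$, where $M_i\in\{\wh A_i,\ol A_i,\sZ^g\}$ and not all $M_i$ are formal groups. By Lemma \ref{mackey} these products are divisible, except possibly $\sZ^g\otimes\ol A_2$ and $\ol A_1\otimes\sZ^g$ when $r=2$. The exceptions are not needed in the case of good reduction. Each has order at most $q^{3g^2}$, since $|\cA_i(\kappa)|\le(1+\sqrt q)^{2g}\le q^{3g}$.
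\end{proof}

\subsection{Restricting a character to curves}
Let $\Xi$ be the $p$-primary part of $K^*$. Put $\cU=\prod\cA_i$ and $d=\sum g_i$. For $\chi\in\Xi$ and $x=(a_1,\dots,a_r)\in\cU(L)$, we write $\chi_L(x)=\chi(\{a_1,\dots,a_r\}_L)$.

Choose \'etale coordinates near the origin of each $\cA_i$ that vanish on the zero section. They identify $\prod\wh A_i(L)$ with $\fm_L^d$, whose elements we call \emph{formal points}. The logarithm of a commutative formal group over $\cO_F$ has integral partial derivatives. For $j\ge2$ it identifies the points congruent to $0$ modulo $p^j$ with the vectors divisible by $p^j$, and it turns norms into traces. The series $\exp(p^2X)$ has entries in $p^2\cO_F\langle X\rangle$. In particular, if $p^N\chi=0$, then
\begin{equation}\label{cont}
\chi_L(x)\text{ depends only on }x\bmod p^{N+2},\qquad x\in\cU(\cO_L).
\end{equation}

Let $\gamma\in\cO_F[s]^d$ with $\gamma(0)\in\fm_F^d$. Pull back the \'etale coordinate map along $\gamma:\mathbb A^1\to\mathbb A^d$, and shrink around the point of the special fiber given by $s=0$ and the origin. We obtain a smooth affine curve $\cC/\cO_F$ with geometrically integral fibers and a morphism $\cC\to\cU$. One residue disc of $\cC$ has parameter $s\in\fm_L$ and is mapped by $s\mapsto\gamma(s)$. Let $C$ be the smooth completion of $\cC_F$. By Weil reciprocity, $\chi$ induces a character of $\Pic(C)$, which we also call $\chi$.

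\begin{lem}\label{analytic}
Let $\chi\in\Xi$ and $\gamma\in(s\cO_F\langle s\rangle)^d$. There is $G\in sF[[s]]$ with bounded derivative such that
\[\chi_L(\gamma(s+\epsilon))-\chi_L(\gamma(s))=\psi_L\big(G(s+\epsilon)-G(s)\big)\]
for all $L/F$, $s\in\fm_L$ and $\epsilon\in p^2\cO_L$.
\end{lem}

\begin{proof}
By \eqref{cont} we may assume that $\gamma$ is polynomial. Let $\mathcal J/\cO_F$ be the N\'eron model of the Jacobian of $C$. The Abel--Jacobi map based at $s=0$ extends to $\iota:\cC\to\mathcal J$. On the points of $\mathcal J(\cO_F)$ congruent to $0$ modulo $p^2$, we have $\chi=\psi_F\circ\omega\circ\log$ for some $F$-linear form $\omega$ on $\Lie\mathcal J_F$. The left side of the formula equals $\chi(\Nm_{L/F}(\iota(s+\epsilon)-\iota(s)))$, and $\iota(s+\epsilon)-\iota(s)\equiv0$ modulo $p^2$. So we can take $G=\omega\circ\log\circ\,\iota$.
\end{proof}

\begin{defn}
For $m\ge0$, let $\Xi_m\subset\Xi$ consist of the $\chi$ such that, for every unramified $L/k$, the function $\chi_L$ on $\cU(\cO_L)$ factors through $\cU(\cO_L/\pi^{m+1})$.
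\end{defn}

By \eqref{cont}, $\Xi=\bigcup_m\Xi_m$.

\begin{lem}\label{level}
\begin{enumerate}
\item[(i)] Every $\chi\in\Xi_0$ vanishes on $\wh K$.
\item[(ii)] Let $\chi\in\Xi_m$ with $m\ge1$, and let $F/k$ be unramified. For $x\in\fm_F^d$ and $\xi\in\kappa_F^d$ put $\Theta(x,\xi)=\chi_F(x+\pi^m\xi)-\chi_F(x)$, where the addition is coordinatewise. Then
\[\Theta(x+\pi tw,\epsilon\ol w)=\Theta(x,\epsilon\ol w)\qquad(w\in\cO_F^d,\ t\in\cO_F,\ \epsilon\in\kappa_F).\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi\in\Xi_m$ with $m\ge0$. Consider a curve $\cC$ as above over an unramified $F$, with special fiber $Z$. Take a normal projective compactification of $\cC$, and contract the components of its special fiber that do not meet $\cC$. This is possible because $\cO_F$ is henselian \cite[Theorem 8.3.36]{Liu}. We get a normal projective curve $\ol\cC\supset\cC$ whose special fiber $\ol Z$ is geometrically integral. Its Picard scheme is smooth. Put
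\[P^j=\ker\big(\Pic(\ol\cC)\to\Pic(\ol\cC/\pi^j)\big).\]
Then $P^j/P^{j+1}\simeq H^1(\ol Z,\cO_{\ol Z})$ for $j\ge1$, and $\chi$ kills $P^j$ for large $j$.

Let $z=0$ be a local equation of an unramified lift of a closed point of $Z$. The difference between the divisors $z+\pi^ju=0$ and $z=0$ through this point lies in $P^j$. Its class in $H^1(\ol Z,\cO_{\ol Z})$ is that of the principal part $u/z$. Such classes generate this group, because $H^1(\ol Z,\cO(D))=0$ for a reduced divisor $D\subset Z$ of large degree. If $j>m$, then $\chi$ kills these differences, by the definition of $\Xi_m$. Descending induction shows that $\chi$ kills $P^{m+1}$.

For (ii), take $\gamma(s)=x+sw$. The two sides are the values of $\chi$ on the divisors $[\pi t+\pi^m\epsilon]-[\pi t]$ and $[\pi^m\epsilon]-[0]$. These have the same class in $P^m/P^{m+1}$.

For (i), we first note that $\chi$ vanishes at all unramified integral points $(a_1,\dots,a_r)$. Indeed, let $p^N\chi=0$. Over a suitable unramified extension, $a_1$ is congruent modulo $\pi$ to a multiple of $p^N$, and $a_2$ is a norm from this extension. The group $\Pic(\ol Z)$ is generated by closed points of $Z$, which have unramified lifts. Since $\chi$ kills $P^1$, it therefore kills $\Pic(\ol\cC)$.

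Now let $x\in\fm_L^d$ with $L$ arbitrary. Let $F$ be the maximal unramified subextension of $L/k$, and let $t$ be a uniformizer of $L$. Then $x=\gamma(t)$ for some $\gamma\in(s\cO_F[s])^d$. The point $s=t$ defines a divisor in the regular locus of $\ol\cC$, hence a Cartier divisor. So $\chi_L(x)=0$.
\end{proof}

\section{Explicit local structure of the characters}\label{local}

In this section we bound the index $[\Xi:\Xi_0]$ and prove Theorem \ref{somekawa}.

\subsection{Unramified points}
We begin with a single step of the filtration.

\begin{prop}\label{step}
Let $m\ge1$. If $r=2$, then $[\Xi_m:\Xi_{m-1}]\le q^{g^2}$. If $r\ge3$, then $\Xi_m=\Xi_{m-1}$.
\end{prop}

\begin{proof}
All fields in this proof are unramified over $k$. Let $\chi\in\Xi_m$. For integral points $a_j$ with $j\ne i$, there is a unique $\phi_i((a_j)_{j\ne i})\in\kappa_L^{g_i}$ such that
\[\chi_L(a_1,\dots,\pi^m\xi,\dots,a_r)=\psi_L\big(\xi\cdot\phi_i((a_j)_{j\ne i})\big)\qquad(\xi\in\kappa_L^{g_i}).\]
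The map $\phi_i$ is additive in each variable, and it is independent of $L$ by the projection formula. We have $\chi\in\Xi_{m-1}$ exactly when all $\phi_i$ vanish. Since $\cA_j(\ol\kappa)$ is $p$-divisible, $\phi_i$ is determined by its values on formal points.

When $\pi^m\xi$ is added to a formal point, coordinatewise addition agrees with the group law modulo $\pi^{m+1}$. Write $x+\pi^2u=x+\pi(w+\pi u)-\pi w$ and apply Lemma \ref{level}(ii) twice. This shows that $\Theta(x,\xi)$ depends only on $x$ modulo $\pi^2$. So the same holds for $\phi_i$ on formal points, and $\phi_i$ is determined by the function
\[\tau_i(\xi_1,\dots,\xi_r)=\xi_i\cdot\phi_i((\pi\xi_j)_{j\ne i})\in\ol\kappa,\qquad \xi_j\in\ol\kappa^{g_j}.\]

Apply Lemma \ref{level}(ii) with $x=(0,0,\pi\xi_3,\dots,\pi\xi_r)$, $\ol w=(\xi_1,\xi_2,0,\dots,0)$ and $t=1$, and expand by multilinearity. The term containing both $\pi^m\epsilon\xi_1$ and $\pi^m\epsilon\xi_2$ occurs on each side. What remains is $\psi_L(\epsilon(\tau_1+\tau_2))=0$ for all $\epsilon$. Hence $\tau_1+\tau_2=0$, and likewise $\tau_i+\tau_j=0$ whenever $i\ne j$. As $\tau_j$ is $\ol\kappa$-linear in $\xi_j$, every $\tau_i$ is $\ol\kappa$-multilinear.

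If $r=2$, then $\chi\mapsto\tau_1$ embeds $\Xi_m/\Xi_{m-1}$ in the space of bilinear forms on $\kappa^{g_1}\times\kappa^{g_2}$. This proves the first claim.

If $r\ge3$, put $\sigma=\tau_1+\tau_2+\tau_3$, which equals $\tau_3$. Take $x=(0,0,0,\pi\xi_4,\dots,\pi\xi_r)$ and $\ol w=(\xi_1,\xi_2,\xi_3,0,\dots,0)$. For all $t,\epsilon\in\kappa_L$, the same expansion gives
\[\psi_L(t^2\epsilon\,\sigma)=0\quad\text{if }m\ge2,\qquad\psi_L\big((t^2\epsilon+t\epsilon^2)\sigma\big)=0\quad\text{if }m=1.\]
The set of values of either cubic form is stable under multiplication by cubes, and the cubes span $\kappa_L$ additively once $|\kappa_L|>4$. So $\sigma=0$, and all $\tau_i$ vanish.
\end{proof}

\subsection{Tamely ramified points}
From now on $r=2$, $A=A_1$ and $B=A_2$. Let $k^t$ be the maximal tamely ramified extension of $k$, with integers $\cO^t$ and maximal ideal $\fm^t$. In this subsection $F,L\subset k^t$. The symbol $O(1)$ denotes a quantity whose valuation is bounded below by an \emph{absolute} constant, independent of $p$, $k$, $A$, $B$, $\chi$ and the points involved. Standard basis vectors are written $\be_i$.

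If a bounded power series over $F$, in any number of variables, takes values $O(1)$ on $\fm^t$, then its coefficients are $O(1)$. To see this, evaluate it at $\pi^{1/l}u$, where $u$ is a general tuple of unramified units and $l\to\infty$ is prime to $p$.

\begin{lem}\label{unique}
Let $G\in yF\langle y\rangle$. If $\psi_L(G(y))=0$ for all unramified $L/F$ and all $y\in\cO_L$, then $v(G')\ge-1$.
\end{lem}

\begin{proof}
Suppose $v(G')=-m$ with $m>1$. Choose $L$ and $y\in\cO_L$ with $v(G'(y))=-m$. If $v(\epsilon)\ge m$ and $i\ge2$, the $i$-th Taylor term of $G(y+\epsilon)$ has valuation at least $(i-1)m-v(i)>0$. So $\psi_L(G'(y)\epsilon)=0$ for all such $\epsilon\in L$. This says that $\psi_L(\cO_L)=0$, which is false.
\end{proof}

Let $\chi\in\Xi$. For $a\in\wh A(k^t)$ and $b\in\wh B(k^t)$, choose $\lambda(b)\in k(b)^{g_1}$ and $\mu(a)\in k(a)^{g_2}$ such that
\begin{equation}\label{deflambda}
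\chi_L(\exp x,b)=\psi_L(x\cdot\lambda(b)),\qquad\chi_L(a,\exp y)=\psi_L(y\cdot\mu(a))
\end{equation}
for all vectors $x,y$ with entries in $p^2\cO_L$. By the projection formula, a choice that works over the field of definition of the point works over every larger $L$. The choices are unique modulo $p^{-2}\fm^t$. Therefore $\lambda$ and $\mu$ are bounded functions, and they are additive up to $O(1)$, both in the point and in $\chi$.

\begin{lem}\label{oneform}
Let $\gamma=(a,b)\in(s\cO_F\langle s\rangle)^{g_1+g_2}$. There is a bounded $h\in F[[s]]$ such that
\begin{equation}\label{form}
\lambda(b(s))\cdot(\log a)'(s)+\mu(a(s))\cdot(\log b)'(s)=h(s)+O(1)\qquad(s\in\fm^t).
\end{equation}
\end{lem}

\begin{proof}
We show that $h=G'$ works, where $G$ is given by Lemma \ref{analytic}. Fix $s$ and enlarge $F$ to contain it. Write
\[\log a(s+p^2y)-\log a(s)=\sum_{i\ge1}x_iy^i,\qquad\log b(s+p^2y)-\log b(s)=\sum_{j\ge1}u_jy^j.\]
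The vectors $x_i,u_j$ are divisible by $p^2$ and tend to $0$. For $y\in\cO_L$, bilinearity gives
\begin{multline}\label{expand}
\psi_L\Big(G(s+p^2y)-G(s)-\lambda(b(s))\cdot\sum_ix_iy^i-\mu(a(s))\cdot\sum_ju_jy^j\Big)\\
=\sum_{i,j\ge1}\chi_L\big(\exp(x_iy^i),\exp(u_jy^j)\big).
\end{multline}
By \eqref{cont}, only finitely many pairs $(i,j)$ contribute. By Lemma \ref{analytic}, the $(i,j)$ term equals $\psi_L(G_{ij}(y))$ for $y\in p^2\cO_L$, for some series $G_{ij}$. Replacing $y$ by $py$ multiplies this term by $p^{i+j}$. Lemma \ref{unique}, applied to $G_{ij}(p^3y)-p^{i+j}G_{ij}(p^2y)$, gives $v(G_{ij}'(0))\ge-4$.

Now apply Lemma \ref{unique} to the difference of the two sides of \eqref{expand} on the disc $p^2\cO_L$, and look at the linear coefficient. Since $x_1=p^2(\log a)'(s)$ and $u_1=p^2(\log b)'(s)$, we obtain \eqref{form} with an error of valuation at least $-6$.
\end{proof}

Call $(\lambda,\mu)$ \emph{admissible} if it is an $\cO$-linear combination of pairs attached to elements of $\Xi$. By the ultrametric inequality, an admissible pair is again bounded and additive up to $O(1)$, and it satisfies Lemma \ref{oneform}. Put $\lambda^\circ=\lambda\circ\exp$ and $\mu^\circ=\mu\circ\exp$. For $z\in\cO^t$, define a $g_1\times g_2$ matrix $D(z)$ by
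\[D(z)_{ij}=p^{-2}\big(\lambda_i^\circ(zp^2\be_j)-z\lambda_i^\circ(p^2\be_j)\big).\]
The matrix $\delta=D(\pi)$ has entries in $k$ and depends $\cO$-linearly on the pair.

\begin{prop}\label{derivation}
Let $(\lambda,\mu)$ be admissible.
\begin{enumerate}
\item[(i)] For every $P\in W[T]$ we have $D(P(\pi))=P'(\pi)\delta+O(1)$.
\item[(ii)] There is an absolute constant $c$ such that all values of $\lambda$ and $\mu$ have valuation at least $\min(v(\delta),0)-c$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x,y$ have entries in $p^2\cO^t$, and apply \eqref{form} to $(\exp(sx),\exp(sy))$. We get
\[h(s)=x\cdot\lambda^\circ(sy)+y\cdot\mu^\circ(sx)+O(1).\]
So the series $h(s+s')-h(s)-h(s')$ has values $O(1)$, and hence coefficients $O(1)$. For $i\ge2$, some $\binom ij$ with $0<j<i$ has valuation at most $1$. It follows that $h(s)=h'(0)s+O(1)$. In particular $h(pz)=zh(p)+O(1)$ for $z\in\cO^t$. Using additivity and dividing by $p$, we find
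\begin{equation}\label{key}
x\cdot\big(\lambda^\circ(zy)-z\lambda^\circ(y)\big)+y\cdot\big(\mu^\circ(zx)-z\mu^\circ(x)\big)=O(1).
\end{equation}
The first term is linear in $x$ and the second is linear in $y$. Taking $x=p^2\be_i$, and then $y=p^2\be_j$, we deduce
\begin{equation}\label{leibniz}
\lambda^\circ(zy)=z\lambda^\circ(y)+D(z)y+O(1),\qquad\mu^\circ(zx)=z\mu^\circ(x)-D(z)^{\mathsf T}x+O(1).
\end{equation}
Computing $\lambda^\circ(zz'y)$ in two ways gives $D(zz')=zD(z')+z'D(z)+O(1)$. Also $D$ is additive up to $O(1)$. Thus each entry of $D$ is a derivation $\cO^t\to k^t/p^{-c}\cO^t$, for an absolute constant $c$. This derivation kills $p^N\cO^t$ for large $N$, because $\lambda$ is bounded. It also kills the roots of unity of order prime to $p$. So it kills $W(\kappa')$ for every finite $\kappa'/\kappa$, and (i) follows.

For (ii), multiplying the pair by a power of $\pi$ reduces us to the case $v(\delta)\ge0$. We must then show that $\lambda,\mu=O(1)$. For $l$ prime to $p$ we have $l\pi^{1-1/l}D(\pi^{1/l})=\delta+O(1)$, so $D(\pi^{1/l})=O(1)$. The ring $\cO^t$ is the union of the rings $W(\kappa')[\pi^{1/l}]$. Hence $D=O(1)$ on $\cO^t$, and \eqref{leibniz} gives $\mu^\circ(sx)=s\mu^\circ(x)+O(1)$.

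Let $\beta_j(s)$ be the $j$-th coordinate axis of $\wh B$. Formula \eqref{form} for the curve $(\exp(p^2s\be_i),\beta_j(s))$, which is defined over $k$, now reads
\[p^2\lambda_i(\beta_j(s))=h(s)-s\,\mu^\circ(p^2\be_i)\cdot(\log\beta_j)'(s)+O(1).\]
So $\lambda_i\circ\beta_j$ is a bounded series over $k$, up to $O(1)$. The map $(s_j)\mapsto\sum_j\beta_j(s_j)$, with the sum taken in $\wh B$, is an automorphism of the formal polydisc over $\cO$. By additivity, $\lambda_i=H+O(1)$ on $\wh B(k^t)$ for a bounded series $H\in k[[Y_1,\dots,Y_{g_2}]]$.

Additivity also shows that $H\circ[p]-pH$ has values $O(1)$, and hence coefficients $O(1)$. Multiplication by $p$ is flat on a semi-abelian variety, so $[p]^*$ is injective on $\kappa[[Y_1,\dots,Y_{g_2}]]$. This gives $v(H\circ[p])=v(H)$, and therefore $v(H)=v(H\circ[p]-pH)$. We conclude that $\lambda=O(1)$. The argument for $\mu$ is symmetric.
\end{proof}

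\subsection{A differential equation}
We will see that $\delta$ satisfies a differential equation. The next lemma counts its solutions. Let $\partial:\cO\to\cO$ be the $W$-linear map with $\partial(\pi^l)=l\pi^{l-1}$ for $0\le l<e$. Modulo $\fD$ it is a derivation.

\begin{lem}\label{ode}
Let $b\ge0$ and $\rho\ge1$ be integers, let $U\in M_\rho(\cO)$, and put $\nabla=p^b\partial+U$. The $W$-module $\cO^\rho/(\nabla\cO^\rho+\fD\cO^\rho)$ has length at most $Ce$, where $C$ depends only on $b$ and $\rho$.
\end{lem}

\begin{proof}
Put $J=\lfloor v(\fD)\rfloor$. The standard bound $v(\fD)<1+v(e)$ shows that $p^J$ divides $e$. Let $d_j\le\rho e$ be the number of elementary divisors of the $W$-linear map $\nabla$ that are divisible by $p^j$, zero included. The length in question is at most $\rho e+\sum_{j=1}^Jd_j$. It is therefore enough to prove that
\begin{equation}\label{decay}
d_j\le\rho^2e/p^u\qquad\text{whenever $u\ge0$ is an integer and }2^\rho(b+u+2)\le j\le J.
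\end{equation}
The number $d_j$ is the $\kappa$-dimension of the image of $S=\{y:\nabla y\equiv0\bmod p^j\}$ in $(\cO/p)^\rho$. We claim that the integers $e\,v(y)$, for $y\in S$ with $v(y)<1$, lie in at most $\rho$ classes modulo $p^u$. Each such integer accounts for at most $\rho$ dimensions, so the claim implies \eqref{decay}.

Suppose that $y_0,\dots,y_\rho\in S$ have $v(y_i)<1$ and give distinct classes. Put $B_0=1$ and $B_{t+1}=2B_t+b+u+1$, so that $B_\rho\le j$. Consider the condition
\begin{equation}\label{indep}
v\Big(\sum_{i\le t}z_iy_i\Big)\le B_t+\min_{i\le t}v(z_i)\qquad\text{for all }z_i\in k.
\end{equation}
It holds for $t=0$ and fails for $t=\rho$. Choose $t$ such that it holds for $t$ and fails for $t+1$. Then there are $z_i\in\cO$, not all in $\fm$, with
\begin{equation}\label{relation}
\sum_{i\le t+1}z_iy_i\equiv0\pmod{p^{B_{t+1}}}.
\end{equation}
Condition \eqref{indep} forces $v(z_{t+1})\le B_t$. After multiplying by an element of $\cO$, we may assume that $z_{t+1}=p^{B_t}$.

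Applying $\nabla$ to \eqref{relation} gives $p^b\sum_{i\le t}(\partial z_i)y_i\equiv0$ modulo $p^{B_{t+1}}$. By \eqref{indep}, each $\partial z_i$ is divisible by $p^{B_t+u+1}$. Write $z_i=\sum_{l<e}w_{il}\pi^l$ with $w_{il}\in W$. Then $w_{il}\equiv0$ modulo $p^{B_t+1}$ unless $p^u\mid l$. Let $z_i'$ be the sum of the terms with $p^u\mid l$. We have
\[\sum_{i\le t+1}z_i'y_i\equiv0\pmod{p^{B_t+1}}.\]
Since $p^u\mid e$, each nonzero $z_i'$ has $e\,v(z_i')\equiv0$ modulo $p^u$. So the nonzero terms of this sum have distinct valuations. But the last term has valuation less than $B_t+1$, a contradiction.
\end{proof}

\begin{prop}\label{index}
Let $r=2$. There is an absolute integer $c_1$ such that $\Xi/\Xi_{c_1e}$ is killed by $pe$ and has order at most $q^{Ce}$, where $C$ depends only on $g$.
\end{prop}

\begin{proof}
Fix an absolute integer $c\ge4$ for which Proposition \ref{derivation}(ii) holds. Take it so large that multiplication by $p^c$ sends into $\fm$ both the error in Proposition \ref{derivation}(i) and the error in the additivity of $\chi\mapsto\delta$. Put $\rho=g_1g_2$. We get a homomorphism
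\[\Delta:\Xi\to(k/\fm)^\rho,\qquad\chi\mapsto p^c\delta.\]
Taking $P$ to be the minimal polynomial of $\pi$ over $W$ shows that $\fD$ kills the image of $\Delta$. In particular, $pe$ kills it.

Suppose $\Delta(\chi)=0$. Then the values of $\lambda$ and $\mu$ have valuation at least $-2c$. For unramified $L$, it follows that $\chi_L(\exp x,b)=0$ when $v(x)\ge2c+1$ and $b$ is formal. This extends to all $b\in\cA_2(\cO_L)$. Indeed, over an unramified extension $b$ is a formal point plus a multiple of the order of $\chi$, and $x$ is the trace of a vector of valuation at least $2c+1$. The same holds with the two variables exchanged. So $\ker\Delta\subset\Xi_{c_1e}$ with $c_1=2c+1$.

It remains to bound the image. For an admissible pair put
\[\ell_{ij}=p^{-2}\big(\lambda_i^\circ(p^2\be_j)-\mu_j^\circ(p^2\be_i)\big)\in k.\]
If $p^c\delta\equiv0$ modulo $\fm$, then $p^{2c+3}\ell\equiv0$ modulo $\fm$, by Proposition \ref{derivation}(ii). So $p^c\delta\mapsto p^{2c+3}\ell$ is a well-defined $\cO$-linear map from a submodule of $(k/\fm)^\rho$ to $(k/\fm)^\rho$. The module $k/\fm$ is injective and has endomorphism ring $\cO$. Hence this map is given by a matrix $U\in M_\rho(\cO)$.

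Now let the pair come from $\chi\in\Xi$, and let $z=P(\pi)\in\cO$. Compute $\chi_k(\exp(p^2\be_i),\exp(zp^2\be_j))$ by each of the two formulas in \eqref{deflambda}. Comparing the results gives $\psi(p^4(D(z)_{ij}+z\ell_{ij}))=0$. Multiply by $p^{2c-1}$ and use Proposition \ref{derivation}(i). We find that, in each coordinate,
\[\psi\big(p^{c+3}P'(\pi)\Delta(\chi)+P(\pi)\,U\Delta(\chi)\big)=0.\]
Thus the character $y\mapsto\psi(y\cdot\Delta(\chi))$ of $\cO^\rho$ kills the image of $p^{c+3}\partial+U^{\mathsf T}$. It also kills $\fD\cO^\rho$, and it determines $\Delta(\chi)$. Since $U$ does not depend on $\chi$, Lemma \ref{ode} gives $|\Delta(\Xi)|\le q^{Ce}$.
\end{proof}

\subsection{Proof of Theorem \ref{somekawa}}\label{proofsom}
Here $r\ge2$ is again arbitrary. Characters of order prime to $p$ vanish on $\wh K$, and so do the elements of $\Xi_0$, by Lemma \ref{level}(i). Therefore
\[|K^*|\le|(K/\wh K)^*|\cdot[\Xi:\Xi_0].\]
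If $r\ge3$, both factors equal $1$ by Propositions \ref{nonformal} and \ref{step}. This proves (i). If $r=2$, the same propositions and Proposition \ref{index} give
\[|K^*|\le q^{6g^2}\cdot q^{g^2c_1e}\cdot q^{Ce}\le p^{(6g^2+g^2c_1+C)n},\]
which proves (ii).

In the case of good reduction, $K/\wh K$ is divisible, so $K^*=\Xi$ and $\Xi_0=0$. Over an unramified extension, $[p]$ sends a formal point divisible by $\pi^i$ to one divisible by $\pi^{\min(pi,\,i+e)}$. So for $j=\lceil\log_pe\rceil+c_1$, multiplication by $p^j$ makes every such point congruent to $0$ modulo $\pi^{c_1e+1}$. It follows that $p^j\Xi_{c_1e}\subset\Xi_0$. By Proposition \ref{index}, $K^*$ is killed by $p^{j+1}e\le p^{c_1+2}e^2$. This proves (iii).\qed

\section{Uniform bounds for zero-cycles}

In this section we deduce Theorems \ref{abelian} and \ref{main}. We use repeatedly that, for a finite extension $k'/k$, multiplication by $[k':k]$ on $T(Y)_{\nd}$ factors through $T(Y_{k'})_{\nd}$, by restriction and push-forward.

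\subsection{Abelian varieties}\label{abvar}
Write $K_r(A)=K(k;A,\dots,A)$, with $r$ copies of $A$.

\begin{lem}\label{fourier}
For every $g$ there is an integer $N\ge1$, independent of $k$ and $p$, with the following property. If $A/k$ is principally polarized of dimension $g$ and $A[3]\subset A(k)$, then multiplication by $N$ on $T(A)$ factors through $\bigoplus_{r=2}^{2g}K_r(A)$.
\end{lem}

\begin{proof}
Let $\mathcal P\in\CH^1(A\times A^\vee)$ be the Poincar\'e class. For $a\in A(L)$, let $\mathcal P_a\in\CH^1(A^\vee_L)$ be its restriction. Let $\mathcal F_r:\CH^r(A^\vee)\to\CH_0(A)$ be induced by the correspondence $\mathcal P^{2g-r}$. Fourier inversion gives
\[(-1)^g[-a]=\sum_{r=0}^{2g}\frac{\mathcal F_r(\mathcal P_a^r)}{r!\,(2g-r)!}\]
in the Chow group with rational coefficients. By \cite[Section 2]{DM}, this holds for a section of any abelian scheme over a smooth quasi-projective base over a field.

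Take as base the total space of the universal principally polarized abelian scheme with level $3$ structure over $\Q$, and take the tautological section. Clear the denominators and the torsion, and then specialize. We obtain integers $N\ge1$ and $N_r$, depending only on $g$, such that
\begin{equation}\label{inversion}
N[a]=\sum_{r=0}^{2g}N_r\,\mathcal F_r(\mathcal P_a^r)\quad\text{in }\CH_0(A_L),\qquad\text{for all $L$ and all }a\in A(L).
\end{equation}

For $r\ge2$, define $\Psi_r:K_r(A)\to\CH_0(A)$ by
\[\{a_1,\dots,a_r\}_L\mapsto\Nm_{L/k}\mathcal F_r(\mathcal P_{a_1}\cdots\mathcal P_{a_r}).\]
This rule is multilinear and satisfies the projection formula. It respects Weil reciprocity because it is induced by a correspondence from $A^r$ to $A$. Its values have degree $0$. Its composite with the Albanese map is given by a morphism $A^r\to A$ that is additive in each variable, and such a morphism is zero by rigidity. So $\Psi_r$ takes values in $T(A)$.

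Weil reciprocity also gives homomorphisms $\Phi_r:\CH_0(A)\to K_r(A)$ with $\Phi_r([x])=\{x,\dots,x\}_{k(x)}$. Let $z\in T(A)$. Push \eqref{inversion} forward to $k$ and sum over the points of $z$. The terms with $r=0$ and $r=1$ vanish, because $\deg z=0$ and $\alb(z)=0$. Hence $Nz=\sum_{r\ge2}N_r\Psi_r\Phi_r(z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abelian}]
By Zarhin's trick, $A'=(A\times A^\vee)^4$ has a principal polarization. Since $A$ is a direct factor of $A'$, the group $T(A)$ is a direct summand of $T(A')$. Over $k(A'[15])$ the variety $A'$ is semistable, by Raynaud's criterion \cite[Expos\'e IX, 4.7]{SGA}. Its toric part splits over a further extension of bounded degree, by Minkowski's bound for finite subgroups of $\mathrm{GL}_{8g}(\Z)$.

Thus Lemma \ref{fourier} and Theorem \ref{somekawa} apply to $A'$ over an extension $k'$ whose degree over $k$ is bounded in terms of $g$. The groups $K_r$ with $r\ge3$ are divisible. So there is an integer $N(g)$ such that
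\begin{equation}\label{factor}
\text{multiplication by $N(g)$ on $T(A)_{\nd}$ factors through }K(k';A',A')_{\nd}.
\end{equation}
Theorem \ref{somekawa}(ii) finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{surfaces}
We need a bound on torsion, and a bound on the field of definition of a Kummer structure.

\begin{lem}\label{torsion}
Let $X/k$ be an abelian or $K3$ surface, and let $N\ge1$. The $N$-torsion subgroup of $T(X)_{\nd}$ has order at most $N^{110n}$.
\end{lem}

\begin{proof}
The group $T(X)_{\nd}$ embeds in $\CH^2(X)$. By the Merkurjev--Suslin theorem, the $N$-torsion of $\CH^2(X)$ is a subquotient of $H^3_{\text{\'et}}(X,\mu_N^{\otimes2})$; see \cite{CSS}. Each module $M=H^j_{\text{\'et}}(X_{\kk},\mu_N^{\otimes2})$ has order at most $N^{22}$. By local duality, $H^0(k,M)$ and $H^2(k,M)$ have order at most $|M|$. Tate's Euler characteristic formula then gives $|H^1(k,M)|\le|M|^{n+2}$. The Hochschild--Serre spectral sequence yields the bound $N^{22(n+4)}\le N^{110n}$.
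\end{proof}

\begin{lem}\label{kummer}
Let $X/k$ be a geometrically Kummer $K3$ surface. There are an extension $k'/k$ of absolutely bounded degree and an abelian surface $A/k'$ with $X_{k'}\simeq\Kum(A)$. One can take $A_{\kk}$ to be the abelian surface of any given Kummer structure on $X_{\kk}$.
\end{lem}

\begin{proof}
The Galois group acts on the lattice $\Pic(X_{\kk})$, of rank at most $20$, through a finite group. By Minkowski's bound, the action becomes trivial over an extension of bounded degree. Each of the sixteen exceptional curves $E_i$ is the only effective divisor in its class, so it is then defined over the base field. After a further extension of degree at most $2$, the conic $E_1$ has a rational point. Call the resulting field $k'$.

Now $\Pic(X_{k'})=\Pic(X_{\kk})$, so $\sum E_i$ is divisible by $2$ in $\Pic(X_{k'})$. Form a double cover branched along $\sum E_i$, and contract the sixteen $(-1)$-curves above the $E_i$. The result is a form of the given abelian surface with a rational point, namely the image of $E_1$. It is therefore an abelian surface $A$ with this point as origin, and the covering involution is $-1$.
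\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X$ is a $K3$ surface, and take $k'$ and $A$ as in Lemma \ref{kummer}. Pull-back and push-forward along the double cover give maps
\[A_0(X_{k'})\to T(A)\to A_0(X_{k'})\]
whose composite is multiplication by $2$; see \cite[Section 2.2]{GLo}. We combine this with \eqref{factor}. For both kinds of surface, we find an absolute integer $N$ such that multiplication by $N$ on $T(X)_{\nd}$ factors through a group $K(k'';A',A')_{\nd}$. Here $[k'':k]$ is absolutely bounded, and $A'$ has dimension $16$ and split semistable reduction over $k''$.

By Theorem \ref{somekawa}(ii), $|N\cdot T(X)_{\nd}|\le p^{c'n}$ for an absolute constant $c'$. Lemma \ref{torsion} then gives
\[|T(X)_{\nd}|\le N^{110n}p^{c'n}\le p^{(c'+110\log_2N)n}.\]
This proves (i). Under the hypothesis of (ii), $A'$ has good reduction over $k''$. Theorem \ref{somekawa}(iii) bounds the exponent of $T(X)_{\nd}$ by $Np^{c''}[k'':k]^2e^2$, with $c''$ absolute. This is at most $p^ce^2$ for a suitable absolute constant $c$.
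\end{proof}

\subsection{Optimality}
We close by showing that exponential growth in $n$ cannot be avoided.

\begin{exmp}\label{sharp}
Let $k/\Q_p$ be unramified of degree $n$, and put $N=p^n-1$. Let $E$ be the Tate curve with parameter $p^N$. Then $E[N]=\mu_N\oplus\Z/N$, where the second summand is generated by the class of $p$. The Galois symbol \cite[Proposition 1.5]{Som} and the projection $E[N]\to\mu_N$ give a homomorphism
\[K(k;E,E)\to H^2(k,\mu_N^{\otimes2})\simeq\Z/N.\]
On the symbols of elements of $k^\times$ it is the Hilbert symbol, so it is surjective. Since $T(E\times E)\simeq K(k;E,E)$ by \cite[Corollary 2.4.1]{RS}, we get $|T(E\times E)_{\nd}|\ge p^n-1$.

Let $X=\Kum(E\times E)$. By bilinearity, $-1$ acts trivially on $T(E\times E)$. So the composite $T(E\times E)\to A_0(X)\to T(E\times E)$ is multiplication by $2$, and $|A_0(X)_{\nd}|\ge(p^n-1)/2$.
\end{exmp}

\end{document}
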